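# Algorithms for Nonnegative $C^m(\mathbb R^n)$ Interpolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given nonnegative data at $N$ points of $\mathbb R^n$, we compute a nonnegative $C^m$ interpolant whose norm is within a factor $C(m,n)$ of the infimum. The algorithm is deterministic, works for all $m$ and $n$, and needs no advance bound on the norm. It uses $O(N\log N)$ operations and then answers queries in $O(\log N)$ operations. The same bounds hold for two-sided range restrictions and for exact $C^m$ selection from convex sets. We also prove that nonnegative extension operators of bounded depth, on which the earlier algorithms rest, exist if and only if $m\le2$ or $n=1$.

## 1. Introduction

Fix integers $m,n\ge1$. The space $C^m(\mathbb R^n)$ carries the norm $\|F\|_{C^m}=\sup_x\max_{|\alpha|\le m}|\partial^\alpha F(x)|$. Let $E\subset\mathbb R^n$ have $N\ge2$ points. For $f:E\to[0,\infty)$ and $S\subset E$, put
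$$\|f\|_{C^m_+(S)}:=\inf\{\|F\|_{C^m}:F=f\text{ on }S,\ F\ge0\text{ on }\mathbb R^n\}.$$
We solve the following two problems, in which $C$ depends only on $m$ and $n$.

**Problem 1.** Compute a number $M$ with $C^{-1}M\le\|f\|_{C^m_+(E)}\le CM$.

**Problem 2.** Compute a function $F\ge0$ with $F=f$ on $E$ and $\|F\|_{C^m}\le C\|f\|_{C^m_+(E)}$.

An algorithm *computes* $F$ if, after one-time work, it answers each query $x\in\mathbb R^n$ with the numbers $\partial^\alpha F(x)$, $|\alpha|\le m$.

Our computer is the exact-real machine of [FIL14, §2.2]. Its unit operations are arithmetic, comparison, $\exp$, $\log$, integer part, and finding the smallest dyadic interval containing two given ones. We add one operation: finding the real roots of a polynomial of bounded degree. It is used only to solve semialgebraic problems of bounded size.

Without the sign condition, Fefferman and Klartag [FK] solved both problems in $CN\log N$ operations. With it, Fefferman, Israel and Luli [FIL16, FIL17] proved a nonconstructive finiteness principle, and Problem 2 was posed in [FI]. Jiang and Luli [JL] solved both problems for $m=n=2$. Fefferman, Jiang and Luli [FJL] then treated $m=2$ in all dimensions, with two-sided restrictions. Their results give the following.

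**Theorem 1** ([JL] for $n=2$; [FJL] in general). *Let $m=2$. There is a map $\mathcal E$ sending each pair $(f,M)$ with $\|f\|_{C^m_+(E)}\le M$ to a nonnegative interpolant of norm at most $CM$. It has bounded depth: for each $x$, the $m$-jet of $\mathcal E(f,M)$ at $x$ is determined by $M$ and the values of $f$ on a fixed set of at most $C$ points. After $CN\log N$ operations, this jet can be computed in $C\log N$ operations.*

Our main theorem covers every $m$, and it does not take $M$ as input. Let $\mathbb I=[\tau_-,\tau_+]\cap\mathbb R$, where $-\infty<\tau_-<\tau_+\le\infty$. Define $\|f\|_{S,\mathbb I}$ as above, with $F(\mathbb R^n)\subset\mathbb I$ in place of $F\ge0$. Problems 1 and 2 are the case $\mathbb I=[0,\infty)$. Bounded $\mathbb I$ gives Problem 1 of [FJL].

**Theorem 2.** *For all $m,n\ge1$ there are a constant $C$ and a deterministic algorithm that receives $E$, $\mathbb I$ and $f:E\to\mathbb I$ and has the following properties.*

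*(A) It returns $M\ge0$ and $S\subset E$ with $\#S\le C$ and $C^{-1}M\le\|f\|_{S,\mathbb I}\le\|f\|_{E,\mathbb I}\le CM$.*

*(B) It computes $F:\mathbb R^n\to\mathbb I$ with $F=f$ on $E$ and $\|F\|_{C^m}\le CM$.*

*(C) The one-time work is at most $CN\log N$, the storage is at most $CN$, and a query costs at most $C\log N$.*

The proof also solves the smooth selection problem. Fefferman and Guillén Pegueroles [FP] gave an $N\log N$ algorithm that selects from slightly enlarged bounded convex targets. They left the exact problem open, even in one dimension.

**Theorem 3.** *For $x\in E$, let $K(x)\subset\mathbb R^D$ be nonempty, closed, convex and semialgebraic of complexity at most $b$ (for instance, a polyhedron with boundedly many faces). One can compute $F\in C^m(\mathbb R^n,\mathbb R^D)$ with $F(x)\in K(x)$ for all $x\in E$ and with norm at most $C$ times the infimum. The bounds of Theorem 2(C) hold. Here $C=C(m,n,D,b)$.*

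The one-time work in Theorem 2 reads all of $f$. The next theorem shows that the bounded depth in Theorem 1 cannot be kept. Neither can the sharp finiteness principle of [JL, FJL], which estimates the trace norm from $CN$ fixed subsets of bounded size.

**Theorem 4.** *Let $m\ge3$, $n\ge2$, $K\ge1$ and $N\ge2m$. There is a set $E\subset\mathbb R^n$ of $N$ points with the following properties.*

*(A) Let $\mathcal E$ assign to each $f$ with $\|f\|_{C^m_+(E)}\le1$ a nonnegative interpolant of norm at most $K$. If $\nabla(\mathcal Ef)(0)$ is determined by $f|_S$, then $\#S\ge N-m$.*

*(B) If $S_1,\dots,S_L\subset E$ satisfy $\|f\|_{C^m_+(E)}\le K\max_l\|f\|_{C^m_+(S_l)}$ for all $f\ge0$, then $\sum_l\binom{\#S_l}{m-1}\ge\binom{N-m+1}{m-1}$.*

**Corollary 5.** *Nonnegative extension operators $\mathcal E(f,M)$ with norm and depth bounded independently of $E$ exist if and only if $m\le2$ or $n=1$.*

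The bounds in Theorem 2(C) equal those of [FK] for the unconstrained problem. We do not prove that the logarithms are necessary, and our constants are far too large for practical use.

We indicate the origin of the ideas. The induction on labels, with bases and Calderón–Zygmund cubes, comes from [F05, FIL16]; a related use of transversality appears in [CFIK]. Transition jets computed from small clusters come from [JL], and tests on cubes with a gap between their two outcomes appear in [FIL14].

The main new ingredient is Lemma 3.1. It extracts a small sample of the data such that any solution on the sample is consistent with most of the data. This allows a deterministic form of Clarkson's method [Cl] for constraints that are too numerous to list and can be tested only approximately. For explicit constraints, Clarkson's method was derandomized in [CM]. For randomized methods with implicit constraints, see [Ch, CHJ].

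## 2. Preliminaries

We use the maximum norm $|\cdot|$ on coordinate spaces, and $B(x,r)$ is the closed ball. A cube $Q$ is half-open and has sidelength $\delta_Q$. Its closed concentric dilate is $tQ$. Fix a piecewise polynomial $\chi\in C^m(\mathbb R^n)$ with $0\le\chi\le1$, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$.

Constants $c,C$ depend on $m,n,D,b$ and on the constant parameters of the lemma at hand. An algorithm acting on $N'$ points is *efficient* if it uses at most $C(1+N')\log(2+N')$ operations and $C(1+N')$ storage.

### 2.1. Polynomials and Whitney fields

Let $\mathcal P$ be the space of $\mathbb R^D$-valued polynomials of degree at most $m-1$. Let $J_xF\in\mathcal P$ be the Taylor polynomial of $F$ at $x$. Coefficients are indexed by the set $\mathcal I$ of pairs $i=(\alpha,l)$ with $|\alpha|\le m-1$ and $1\le l\le D$. We write $|i|=|\alpha|$.

A *label* is a subset $\mathcal A\subset\mathcal I$. It is *monotonic* if $(\alpha,l)\in\mathcal A$ and $|\alpha+\gamma|\le m-1$ imply $(\alpha+\gamma,l)\in\mathcal A$. Its *weight* is
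$$w(\mathcal A):=\sum_{i\in\mathcal A}(m-|i|)=\sum_{s=0}^{m-1}\#\mathcal A_{\le s},\qquad \mathcal A_{\le s}:=\{i\in\mathcal A:|i|\le s\}.$$

Let $[P]_{x,\delta}\in\mathbb R^{\mathcal I}$ be the coefficient vector of $h\mapsto\delta^{-m}P(x+\delta h)$, and let $\pi_{\mathcal A}$ be the projection onto $\mathbb R^{\mathcal A}$. Put $|P|_{x,\delta}=|[P]_{x,\delta}|$ and $|P|^{\mathcal A}_{x,\delta}=|\pi_{\mathcal A}[P]_{x,\delta}|$. For $|x-y|\le\delta\le\Delta$, Taylor's formula gives
$$(\delta/\Delta)^m|P|_{x,\delta}\le|P|_{x,\Delta}\le(\delta/\Delta)|P|_{x,\delta},\tag{2.1}$$
$$|[P]_{y,\delta}-[P]_{x,\delta}|\le C\delta^{-1}|x-y|\,|P|_{x,\delta},\tag{2.2}$$
$$|P|^{\mathcal A}_{y,\delta}\le C|P|^{\mathcal A}_{x,\delta}\quad\text{if $\mathcal A$ is monotonic.}\tag{2.3}$$
We often use (2.1) and (2.2) without comment.

The constraints are encoded by *costs* $\kappa_x:\mathcal P\to[0,\infty]$, $x\in E$. These are convex functions whose epigraphs are semialgebraic of bounded complexity. We require the following gluing property.

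**(G)** Let $\theta\in C^m(\mathbb R^n)$ satisfy $0\le\theta\le1$ and $|\partial^\alpha\theta|\le\delta^{-|\alpha|}$ for $|\alpha|\le m$. If $\kappa_x(P),\kappa_x(P'),|P-P'|_{x,\delta}\le M$, then $\kappa_x(J_x(\theta P+(1-\theta)P'))\le CM$.

This is a variant of the convexity condition for shape fields in [FIL16].

A *field* on $S\subset E$ is a family $H=(H^x)_{x\in S}$ in $\mathcal P$. Put
$$\|H\|_0:=\max_{x\ne y}|H^x-H^y|_{x,|x-y|},\qquad\|H\|:=\max\{\|H\|_0,\ \max_x\kappa_x(H^x)\}.$$
Let $\Gamma_\delta(S,M)$ be the set of $P\in\mathcal P$ for which some field $H$ on $S$ satisfies
$$\|H\|\le M\quad\text{and}\quad|H^x-P|_{x,\delta}\le M\ \text{ for all }x\in S.$$
We then say that $H$ *shows* $P\in\Gamma_\delta(S,M)$. These sets shrink as $S$ grows, and for $0\le t\le1$,
$$(1-t)\Gamma_\delta(S,M)+t\,\Gamma_\delta(S,M')\subset\Gamma_\delta(S,(1-t)M+tM').\tag{2.4}$$

**Lemma 2.1.** *Let $0\le\theta\le1$ and $|\partial^\alpha\theta|\le L\delta^{-|\alpha|}$ for $|\alpha|\le m$, where $L\ge1$. Let $H,H'$ be fields on $S$ with $\|H\|$, $\|H'\|$ and all $|H^x-H'^x|_{x,\delta}$ at most $M$. Put $Z^x=J_x(\theta H^x+(1-\theta)H'^x)$. Then $\|Z\|$ and all $|Z^x-H'^x|_{x,\delta}$ are at most $C(L)M$.*

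*Proof.* Property (G) at scale $\delta/L$ bounds the costs. Put $U=H-H'$, so that $Z^x-H'^x=J_x(\theta U^x)$. The Leibniz rule gives the second bound. That bound also controls the pairs with $|x-y|\ge\delta$ in $\|Z\|_0$. For $|x-y|<\delta$, write
$$J_x(\theta U^x)-J_y(\theta U^y)=J_x(\theta(U^x-U^y))+(J_x-J_y)(\theta U^y).$$
The Leibniz rule bounds the first term. Taylor's theorem bounds the second, since the $m$-th derivatives of $\theta U^y$ are at most $CM$ on $B(y,\delta)$. ∎

### 2.2. Standard algorithms

Semialgebraic problems of bounded size take $C$ operations [BPR]. This includes deciding a first-order sentence, computing an infimum, and choosing a point of a nonempty set. We use this freely for questions about boundedly many points of $E$.

The following structures can be built efficiently from a finite set $X$.

- **Callahan–Kosaraju pairs** [CK]. For fixed $\gamma>0$, this is a list of at most $C\#X$ pairs from $X$. For any distinct $x,y\in X$, some listed pair $(x',y')$ has $|x-x'|,|y-y'|\le\gamma|x-y|$.
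- **Approximate nearest neighbors** [AMNSW]. Given $y$, this structure returns in $C\log(2+\#X)$ operations a point of $X$ within $2\operatorname{dist}(y,X)$ of $y$.
- **The compressed quadtree** [HP, Ch. 2]. This is the tree of the distinct nonempty sets $X\cap Q$, for $Q$ in a dyadic grid. We translate $E$ into $[1,\infty)^n$ for this purpose.

**Lemma 2.2.** *Let $\gamma$ be a small constant.*

*(A) For a field $H$ on $X$, $\|H\|_0$ is at most $C$ times the corresponding maximum over the listed pairs.*

*(B) One can efficiently compute a spanning tree on $X$ such that, for all $x,y$, the edges of the path from $x$ to $y$ have length at most $2|x-y|$.*

*Proof.* (A) Let $(x,y)$ attain $\|H\|_0$, and pass through $H^{x'}$ and $H^{y'}$. By (2.1) and (2.2), the two outer differences contribute at most $C\gamma\|H\|_0$, which can be absorbed.

(B) By induction on $|x-y|$, the graph of listed pairs contains a path from $x$ to $y$ with edges of length at most $2|x-y|$. Take a minimum spanning tree of this graph. Its paths minimize the longest edge. ∎

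We need Whitney's construction in the following form.

**Lemma 2.3.** *For $x\in X$, let $F_x\in C^m_{\rm loc}$ have $m$-th derivatives bounded by $M$, and suppose that $\|(J_xF_x)_{x\in X}\|_0\le M$.*

*(A) There is $F$ with $m$-th derivatives bounded by $CM$ and $F=F_x$ near each $x\in X$.*

*(B) Suppose also that $|J_xF_x|_{x,1}\le M$ for all $x$, and let $a\in\mathbb R^D$ with $|a|\le M$. Then we can arrange that $\|F\|_{C^m}\le CM$ and that each $F(y)$ is a convex combination of $a$ and the $F_x(y)$.*

*After efficient one-time work, a query for $F$ takes $C\log(2+\#X)$ operations and $C$ queries for the $F_x$.*

*Proof.* For a dyadic cube $Q$ with center $c_Q$, let $x_Q$ be the approximate nearest neighbor returned for $c_Q$. Call $Q$ *active* if $10\delta_Q\le|c_Q-x_Q|\le100\delta_Q$.

Write $d(y)=\operatorname{dist}(y,X)$. For $y\notin X$, the cube containing $y$ with $20\delta_Q\le d(y)<40\delta_Q$ is active. If $Q$ is active, then $4\delta_Q\le d\le101\delta_Q$ on $2Q$. Normalizing the functions $\chi((\cdot-c_Q)/\delta_Q)$, for active $Q$, therefore gives a partition of unity $(\theta_Q)$ on $\mathbb R^n\setminus X$. It has bounded overlap, and $|\partial^\alpha\theta_Q|\le C\delta_Q^{-|\alpha|}$.

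Put $F_Q=F_{x_Q}$, except that in (B) we put $F_Q=a$ when $\delta_Q>1$. By Taylor's theorem, $|\partial^\alpha(F_Q-F_{Q'})|\le CM\delta_Q^{m-|\alpha|}$ on $2Q\cap2Q'$. Set
$$F=\sum_Q\theta_QF_Q=F_{Q'}+\sum_Q\theta_Q(F_Q-F_{Q'}).$$
The second expression gives the bounds. Near $x\in X$, every contributing cube has $F_Q=F_x$. A query at $y$ involves only the $C$ cubes near $y$ of size comparable to $d(y)$. ∎

### 2.3. The costs for Theorems 2 and 3

For Theorem 3, let $\kappa_x(P)=0$ if $P(x)\in K(x)$, and $\kappa_x(P)=\infty$ otherwise. Property (G) is immediate.

For Theorem 2, take $D=1$. We use the description of nonnegative jets in [FIL17]. Let $\kappa_x^+(P)$ be the infimum of all $M$ for which some homogeneous polynomial $T$ of degree $m$, with coefficients bounded by $M$, satisfies
$$P(x+h)+T(h)+M|h|^m\ge0\ \text{ for all }h,\qquad\liminf_{h\to0}\frac{P(x+h)+T(h)}{|h|^m}\ge0.$$
If $P(x)=f(x)$, set
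$$\kappa_x(P)=\max\{\kappa_x^+(P-\tau_-),\ \kappa_x^+(\tau_+-P)\},$$
omitting the second term if $\tau_+=\infty$. Otherwise set $\kappa_x(P)=\infty$. These functions are convex and semialgebraic of bounded complexity.

**Lemma 2.4.** *(A) If $F:\mathbb R^n\to\mathbb I$ is $C^m$, has $m$-th derivatives bounded by $M$, and satisfies $F(x)=f(x)$, then $\kappa_x(J_xF)\le CM$.*

*(B) If $\kappa_x(P)\le M$ and $M>0$, there is a $C^m$ function $F_x:\mathbb R^n\to\mathbb I$ with $J_xF_x=P$ and $m$-th derivatives bounded by $CM$. A query for $F_x$ takes $C$ operations.*

*(C) Property (G) holds.*

*Proof.* (A) Take for $T$ the Taylor term of degree $m$, with the appropriate sign.

(B) First suppose that $\kappa_x^+(P)\le M$, and choose $T$ for the constant $2M$. The functions $\chi_l(h)=\chi(2^{-l}h)-\chi(2^{1-l}h)$, $l\in\mathbb Z$, form a nonnegative partition of unity on $h\ne0$. Let $b_l$ be the maximum of the negative part of $P(x+h)+T(h)$ on $2^{l-2}\le|h|\le2^l$. Then $b_l\le2M2^{lm}$, and $b_l=o(2^{lm})$ as $l\to-\infty$. Hence
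$$F^+(x+h):=P(x+h)+T(h)+\sum_lb_l\chi_l(h)$$
is nonnegative and $C^m$. It has jet $P$ at $x$ and $m$-th derivatives bounded by $CM$. A query involves boundedly many $b_l$.

Now let $\kappa_x(P)\le M$, and form $F^+$ for $P-\tau_-$. If $\tau_+=\infty$, take $F_x=\tau_-+F^+$. Otherwise we may assume by symmetry that $f(x)\le(\tau_-+\tau_+)/2$. Define $r$ by $Mr^m=\tau_+-\tau_-$. The two-sided inequalities give $|P-\tau_-|\le CMr^m$ on $B(x,r)$, and so $|\nabla F^+|\le CMr^{m-1}$ there. Thus $F^+\le Mr^m$ on $B(x,cr)$. Take $F_x=\tau_-+\chi((\cdot-x)/(cr))F^+$.

(C) It suffices to treat $\kappa_x^+$. Let $F,F'$ be the nonnegative functions just constructed for $P,P'$. Then $F'+\chi((\cdot-x)/\delta)\,\theta\,(F-F')$ is nonnegative, has the required jet, and has $m$-th derivatives bounded by $CM$. Argue as in (A). ∎

## 3. Optimization over small subsets

A *witness on* $Y\subset E$ consists of a cube $Q$, numbers $\delta,M>0$, a polynomial $P$, and a field showing $P\in\Gamma_\delta(Y\cap Q,M)$. When we do not mention $Q$, it contains $E$. A set $S\subset E$ *passes the witness with slack* $L$ if $P\in\Gamma_\delta(S\cap Q,LM)$.

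### 3.1. Deterministic sampling

**Lemma 3.1.** *Given $k\ge1$ and $0<\varepsilon<1$, there is $L\ge1$ with the following property. From $W\subset X\subset E$ one can efficiently compute a set $R$ with*
$$W\subset R\subset X,\qquad\#R\le\#W+\varepsilon\#X+C.$$
*From any witness on $R$ one can then efficiently compute $V\subset X\setminus W$ with $\#V\le\varepsilon\#X$, such that every $S\subset X\setminus V$ with $\#S\le k$ passes the witness with slack $L$.*

*Proof.* Put $p=\varepsilon/20$, and let $s\ge1/p$ be a large integer chosen below. If $\#X\le s$, take $R=X$ and $V=\varnothing$. Assume that $\#X>s$.

*Step 1: pieces.* Split the tree of Lemma 2.2(B) into edge-disjoint subtrees with fewer than $2s$ edges, all but one having at least $s$ edges. To do so, root the tree and work upward. At each vertex, collect the remaining branches one at a time, and cut off a group as soon as it has at least $s$ edges.

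Call the vertex sets $\Pi$ of these subtrees *pieces*. Their number is $t\le2\#X/s$. A *portal* is a point lying in more than one piece, and $\partial\Pi$ is the set of portals in $\Pi$. Counting edges gives $\sum\#\Pi=\#X+t-1$. Hence $\sum\#\partial\Pi\le2t$.

Put into $R$ the set $W$, all portals, and all pieces with more than $1/p$ portals. Apart from $W$, these are at most $2t+4pst\le12p\#X$ points.

*Step 2: bad sets.* For a piece $\Pi$, consider parameters $q=(Q,\delta,P,M',(U^z)_{z\in\partial\Pi})$. Let $T\subset\Pi$ with $\#T\le k$. Call $T$ *$q$-good* if there is a field $H$ on $(T\cap Q)\cup\partial\Pi$ such that

- $\|H\|_0\le M'$ and $H=U$ on $\partial\Pi$;
- the restriction of $H$ to $T\cap Q$ shows $P\in\Gamma_\delta(T\cap Q,M')$.

Otherwise call $T$ *$q$-bad*.

Suppose that $\#\partial\Pi\le1/p$. We claim that some $R_\Pi\subset\Pi$ with $\#R_\Pi\le4ps$ satisfies the following for every $q$.

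$(*)$ If $R_\Pi\cup W$ contains no $q$-bad set, then some $V_\Pi\subset\Pi\setminus W$ with $\#V_\Pi\le ps$ meets every $q$-bad set.

The dimension of the parameter space is bounded independently of $s$. So is the complexity of each semialgebraic set $\{q:T\text{ is $q$-bad}\}$. There are at most $(2s+1)^k$ sets $T$. Moreover, $l$ polynomials of degree at most $e$ in $d$ variables have at most $(Cel)^d$ sign vectors [BPR, Ch. 7]. Therefore, as $q$ varies, at most $s^{C}$ distinct families of bad sets occur, with $C$ independent of $s$.

Fix such a family. If one of its members lies in $W$, then $(*)$ is vacuous. Otherwise choose a maximal subfamily whose members are pairwise disjoint outside $W$. If it has at most $ps/k$ members, its union minus $W$ serves as $V_\Pi$.

Suppose it has more members. Form $R_\Pi$ by including each point of $\Pi$ independently with probability $p$. The probability that no member lies in $R_\Pi\cup W$ is at most $(1-p^k)^{ps/k}$. Fix $s$ so large that $s^C(1-p^k)^{ps/k}<1/2$. By Markov's inequality, $\#R_\Pi\le4ps$ with probability at least $1/2$. This proves the claim.

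The assertion that $(*)$ holds for all $q$ is a first-order sentence of bounded size. We therefore find $R_\Pi$ *deterministically* in $C$ operations, by trying all subsets of $\Pi$. Add every $R_\Pi$ to $R$. This adds at most $8p\#X$ points, so $R$ has the stated size.

*Step 3: using a witness.* Let a witness on $R$ be given. By Lemma 2.3(A), its field extends from $R\cap Q$ to a field $U$ on $R$ with $\|U\|_0\le M':=CM$. If $R\cap Q=\varnothing$, take $U=0$. This fixes $q$ for each piece, and no subset of $R$ is $q$-bad. Find the sets $V_\Pi$ by exhaustive search, and let $V$ be their union. Then $\#V\le pst\le\varepsilon\#X$.

Let $S\subset X\setminus V$ with $\#S\le k$. Each $S\cap\Pi$ is $q$-good. The corresponding fields agree at the portals, so together they define a field $H$ on $S\cap Q$. It remains to compare $H^x$ and $H^y$ when $x\in\Pi$, $y\in\Pi'$, and no piece contains both points.

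The tree path from $x$ to $y$ leaves $\Pi$ at a portal $x'$ after fewer than $2s$ edges. Hence $|x-x'|\le4s|x-y|$. Likewise, some $y'\in\partial\Pi'$ has $|y-y'|\le4s|x-y|$. Passing through $U^{x'}$ and $U^{y'}$ gives $|H^x-H^y|_{x,|x-y|}\le C(s)M$. ∎

### 3.2. From improvement to optimization

Order $\mathbb Z\times\mathbb R$ lexicographically, and identify $\mathbb R$ with $\{0\}\times\mathbb R$.

**Lemma 3.2.** *For each $k$ there is $L(k)\ge1$ with the following property. Let $\mathcal S$ be a family of subsets of $X\subset E$, each of size at most $k$, and all containing a given member $S_0\in\mathcal S$. Let $\mu:\mathcal S\to\mathbb Z\times\mathbb R$. Assume that $\mu$ and membership in $\mathcal S$ are computable in $C$ operations.*

*Let* Improve$(Y,S)$ *be a procedure, defined for $S\in\mathcal S$ and $S\subset Y\subset X$ and efficient in $\#Y$, that does one of the following.*

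*(i) It aborts.*

*(ii) It returns $S'\in\mathcal S$ with $S'\subset Y$ and $\mu(S')\ge\mu(S)+1$.*

*(iii) It stops, and returns at most $k$ witnesses on $Y$. Every $S'\in\mathcal S$ that passes all of them with slack $L(k)$ satisfies $\mu(S')\le\mu(S)+C_1$.*

*Then there is an efficient algorithm that ends either with an aborted call, or with a call* Improve$(X,S)$ *that stops. Its running time depends on $C_1$, but $L(k)$ does not.*

*Proof.* Take $L(k)$ from Lemma 3.1 with $\varepsilon=1/(4(k+1)^3)$. We define a recursive routine on sets $Y$ with $S_0\subset Y\subset X$. It ends with a call Improve$(Y,S)$ that stops. An abort ends the whole computation.

If $\#Y$ is below a large constant, maximize $\mu$ over the members of $\mathcal S$ contained in $Y$, and call Improve. Outcome (ii) is impossible.

Otherwise put $W=S_0$ and perform the following round $k+1$ times.

1. Compute the sample $R$ for $W\subset Y$.
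2. Run the routine on $R$, obtaining a set in $\mathcal S$ and witnesses on $R$.
3. Compute the set $V$ for each witness, and add all these sets to $W$.

Let $S$ be the best of the $k+1$ sets obtained. Call Improve$(Y,S)$ repeatedly, replacing $S$ by $S'$, until it stops.

Let $S^*$ maximize $\mu$ among the members of $\mathcal S$ contained in $Y$. The sets added to $W$ in different rounds are disjoint, so in some round they miss $S^*$. Then $S^*$ passes the witnesses of that round, and so $\mu(S^*)\le\mu(S)+C_1$. The final loop therefore makes at most $C_1+1$ calls.

Each sample has at most $(k^2+1)\varepsilon\#Y+C\le\#Y/(2k+2)$ points. The running time satisfies
$$T(N')\le(k+1)\,T\big(N'/(2k+2)\big)+CN'\log N'.$$
Hence $T(N')\le CN'\log N'$. The storage is a geometric sum. ∎

## 4. Algorithm for the trace norm and the interpolant

Fix $\mathcal A,P_0,\delta_0,M$. A set $S\subset E$ is *free* for these data if, for every $x\in S$ and $\xi\in[-1,1]^{\mathcal A}$, some field $H$ showing $P_0\in\Gamma_{\delta_0}(S,M)$ satisfies
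$$\pi_{\mathcal A}[H^x-P_0]_{x,\delta_0}=\xi.$$
Subsets of free sets are free. For $\mathcal A=\varnothing$, freeness just means that $P_0\in\Gamma_{\delta_0}(S,M)$.

**Main Lemma.** *For each monotonic $\mathcal A$ and each $M\ge1$ there are a constant $C$ and an efficient algorithm as follows. Given $X\subset E$, $P_0\in\mathcal P$ and $0<\delta_0\le1$, it returns either a field showing $P_0\in\Gamma_{\delta_0}(X,C)$, or a set $S\subset X$ with $\#S\le C$ that is not free.*

We prove this in Section 6.

*Proof of Theorems 2 and 3 assuming the Main Lemma.* Use the costs of Section 2.3. If the zero function satisfies all the constraints, return it. Otherwise fix a point $x_*\in E$ where it fails. Put
$$\lambda(S)=\inf\{M:0\in\Gamma_1(S,M)\}.$$
Then $0<\lambda(S)<\infty$ whenever $x_*\in S$.

For $t>0$, the costs $t^{-1}\kappa_x(t\,\cdot)$ satisfy our hypotheses with the same constants. Apply the Main Lemma to them with $\mathcal A=\varnothing$, $P_0=0$ and $M=\delta_0=1$. For any $Y\subset E$, we obtain efficiently either a field showing $0\in\Gamma_1(Y,Ct)$, or a set $T\subset Y$ with $\lambda(T)\ge t$ and $\#T<k$. Here $k$ is a constant.

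Let $\mathcal S$ consist of the subsets of $E$ of size at most $k$ that contain $x_*$, and let $\mu=\log_2\lambda$. The procedure Improve$(Y,S)$ runs the above test with $t=2\lambda(S)$. It either returns $T\cup\{x_*\}$, or stops with the field as its witness. Any $S'$ passing that witness with slack $L(k)$ has $\lambda(S')\le C\lambda(S)$.

Lemma 3.2 now yields a set $S$ and a field $H$ showing $0\in\Gamma_1(E,CM)$, where $M=\lambda(S)$. By Taylor's theorem and Lemma 2.4(A), every solution on $S$ has norm at least $cM$.

Finally, apply Lemma 2.3(B). For Theorem 2, let $F_x$ be the extension of $H^x$ from Lemma 2.4(B), and let $a=f(x_*)$. For Theorem 3, let $F_x=H^x$ and $a=0$. The resulting function is a solution of norm at most $CM$, and it has the stated query time. ∎

## 5. Bases and convex sets of jets

Let $\mathcal B$ be a nonempty label. A *$\mathcal B$-basis at $(x,\Delta)$* is a family $(P_i)_{i\in\mathcal B}$ whose matrix $U_{ij}=([P_i]_{x,\Delta})_j$ satisfies
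$$U_{ij}=\mathbf 1_{i=j}\ \text{ for }j\in\mathcal B,\qquad|U_{ij}|\le1\ \text{ whenever }|j|>|i|.$$
An *$L$-frame at $(x,\Delta)$ with label $\mathcal B$* is a family of $\#\mathcal B$ polynomials $R_l$ with
$$|R_l|_{x,\Delta}\le L,\qquad|\det(\pi_{\mathcal B}[R_l]_{x,\Delta})_l|\ge1/L.$$
The *weight* of a basis or frame is that of its label. The *hull* of a family is the convex hull of its members and their negatives.

**Lemma 5.1.** *(A) If $(P_i)$ is a basis at $(x,\Delta)$ and $0<t\le1$, then $(t^{m-|i|}P_i)$ is a basis at $(x,t\Delta)$.*

*(B) The hull of a basis at $(x,\Delta)$ contains a $C$-frame $(R_l)$ at $(x,\Delta)$ of at least the same weight, with $|R_l|_{x,\Delta}\le1$.*

*(C) The hull of an $L$-frame at $(x,\Delta)$ contains a basis at $(x,c(L)\Delta)$ with the same label.*

*(D) Let $(R_l)$ be an $L$-frame at $(x,\Delta)$. Some of the polynomials $J_x\big(((\cdot-x)/\Delta)^\gamma R_l\big)$, $|\gamma|<m$, form a $C(L)$-frame at $(x,\Delta)$ with a monotonic label of at least the same weight.*

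*Proof.* (A) The entry $U_{ij}$ is multiplied by $t^{|j|-|i|}$.

(B) For $\#\mathcal B'=\#\mathcal B$, let $U_{\mathcal B'}$ be the matrix formed by the columns in $\mathcal B'$. Up to sign, its determinant is that of the submatrix $T$ with rows $\mathcal B\setminus\mathcal B'$ and columns $\mathcal B'\setminus\mathcal B$.

Suppose that $w(\mathcal B')<w(\mathcal B)$. Then every term of $\det T$ contains an entry with $|j|>|i|$. Let $Z$ be the part of $T$ consisting of these entries, all of which are bounded by $1$. Then $\det(T-Z)=0$. Expanding this determinant bounds $|\det T|$ by $C$ times the largest proper minor of $T$, the empty minor included. Each proper minor equals $\pm\det U_{\mathcal B''}$ for some $\mathcal B''$ with $\#(\mathcal B''\setminus\mathcal B)<\#(\mathcal B'\setminus\mathcal B)$.

Let $\mathcal B^*$ maximize $|\det U_{\mathcal B^*}|$ subject to $w(\mathcal B^*)\ge w(\mathcal B)$. By induction, $|\det U_{\mathcal B'}|\le C|\det U_{\mathcal B^*}|$ for all $\mathcal B'$. By Cramer's rule, $U_{\mathcal B^*}^{-1}U$ has bounded entries. These include the entries of $U_{\mathcal B^*}^{-1}$, since $U_{\mathcal B}$ is the identity. The rows of $cU_{\mathcal B^*}^{-1}U$ give the frame.

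(C) Invert the $\mathcal B$-block of the frame. This gives bounded linear combinations $P_i$ of the frame, with bounded entries and identity $\mathcal B$-block. Rescale as in (A) with a small $t=c(L)$.

(D) Assume $x=0$ and $\Delta=1$. Order $\mathcal I$ by degree, and then lexicographically. Let $\mathcal U$ be the span of the listed polynomials. Let $\mathcal A$ be the set of indices that occur as the first nonzero coefficient of an element of $\mathcal U$.

The space $\mathcal U$ is closed under truncated multiplication by monomials, so $\mathcal A$ is monotonic. The map $\pi_{\mathcal A}:\mathcal U\to\mathbb R^{\mathcal A}$ is bijective, so some $\#\mathcal A$ of the listed polynomials have a nonzero $\mathcal A$-minor. Also, $\#\mathcal A_{\le s}$ is the rank on $\mathcal U$ of truncation to degree $s$. This rank is at least $\#\mathcal B_{\le s}$, where $\mathcal B$ is the label of the frame. Hence $w(\mathcal A)\ge w(\mathcal B)$.

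The largest such minor, over monotonic labels of weight at least $w(\mathcal B)$, is thus a positive continuous function on the compact set of $L$-frames with label $\mathcal B$. It is therefore bounded below. ∎

The next lemma produces the freeness needed to apply the Main Lemma.

**Lemma 5.2.** *For each $M\ge1$ there are $\Lambda(M)$ and $M'$ as follows. Given a $\mathcal B$-basis $(P_i)$ at $(x,\Delta)$ and $\delta\le\Delta/\Lambda(M)$, one can compute in $C$ operations a monotonic $\mathcal A$ with $w(\mathcal A)\ge w(\mathcal B)$ and this property. If $S\subset E\cap B(x,\delta)$ and $P\pm P_i\in\Gamma_\delta(S,M)$ for all $i$, then $S$ is free for $(\mathcal A,P,\delta,M')$.*

*Proof.* By Lemma 5.1(A) we may assume $\Delta=\Lambda\delta$. Apply parts (B) and (D) of that lemma. They give a monotonic $\mathcal A$ and a $C$-frame $T_a=J_x(\psi_aR_a)$, $a\in\mathcal A$. Here $R_a$ lies in the hull of the basis, $|R_a|_{x,\Delta}\le1$, and
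$$\psi_a=\chi((\cdot-x)/\Delta)\,((\cdot-x)/\Delta)^{\gamma_a}.$$
Note that $|\psi_a|\le1$.

Let $H_a^\pm$ show $P\pm R_a\in\Gamma_\delta(S,M)$. Glue $H_a^+$ and $H_a^-$ by Lemma 2.1 at scale $\Delta$, with $\theta=(1\pm\psi_a)/2$. The resulting fields $Z_a^\pm$ show $P\in\Gamma_\delta(S,M')$, where $M'=CM\Lambda^m$.

For $y\in S$, (2.1) gives $|(H_a^\pm)^y-(P\pm R_a)|_{y,\Delta}\le M/\Lambda$. Also $|y-x|\le\Delta/\Lambda$. Hence
$$[(Z_a^\pm)^y-P]_{y,\Delta}=\pm[T_a]_{x,\Delta}+O(M/\Lambda).$$
The vectors $\pm\pi_{\mathcal A}[T_a]_{x,\Delta}$ have convex hull containing $[-c,c]^{\mathcal A}$. For large $\Lambda$, comparison of support functions shows that the perturbed vectors have convex hull containing $[-c/2,c/2]^{\mathcal A}$. Passing to scale $\delta$ multiplies each coordinate by at least $\Lambda$. So, if also $c\Lambda\ge2$, convex combinations of the $Z_a^\pm$ realize every $\xi\in[-1,1]^{\mathcal A}$. ∎

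Now fix a label $\mathcal A$. A convex set $G\subset\mathcal P$ *carries* a basis $(P_i)$ if, for some $P$, it contains all the $P\pm P_i$. Define
$$\rho_x(G):=\sup\{\Delta:G\text{ carries a basis at $(x,\Delta)$ of weight}>w(\mathcal A)\},$$
with $\sup\varnothing=0$. By Lemma 5.1(A), $G$ carries such a basis at every scale below $\rho_x(G)$. Moreover:

**(5.1)** If $G-G$ contains an $L$-frame at $(x,\Delta)$ of weight $>w(\mathcal A)$, then $\rho_x(G)\ge c(L)\Delta$.

Indeed, Lemma 5.1(C) gives a $\mathcal B$-basis $P_i=P_i^+-P_i^-$ with $P_i^\pm\in G$. If $P$ is the average of all the $P_i^\pm$, then $P\pm P_i/(2\#\mathcal B)\in G$. Now use Lemma 5.1(A).

**Lemma 5.3.** *Let $G$ be convex, $P\in G$ and $L\ge1$. Suppose that $|P'-P|_{x,\delta_0}\le L$ for all $P'\in G$. Suppose that for each $a\in\mathcal A$ there is $T_a$ with $P\pm T_a/L\in G$ and $\pi_{\mathcal A}[T_a]_{x,\delta_0}=e_a$, the unit vector. Put $G_\Delta=\{P'\in G:|P'-P|_{x,\Delta}\le1\}$. Then, for $\Delta>0$:*

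*(A) If $\Delta\ge\rho_x(G)$, then*
$$|R|_{x,\Delta}\le C(1+|R|^{\mathcal A}_{x,\Delta})\quad\text{for all }R\in G-G.\tag{5.2}$$

*(B) If $\Delta\le\delta_0$, then $\rho_x(G_\Delta)\ge c\min\{\Delta,\rho_x(G)\}$.*

*Proof.* We first show that, for $\Delta\le\delta_0$,
$$\text{either (5.2) holds, or }\rho_x(G_\Delta)\ge c\Delta.\tag{5.3}$$
Put $T_a^\Delta=(\Delta/\delta_0)^{m-|a|}T_a$. Then $\pi_{\mathcal A}[T_a^\Delta]_{x,\Delta}=e_a$. Also $|T_a|_{x,\delta_0}\le L^2$.

*Case 1: $\max_a|T_a^\Delta|_{x,\Delta}>2L^2$.* At some scale $\Delta'\in(\Delta,\delta_0)$ this maximum equals $2L^2$. Let it be attained by entry $j$ of $T_a^{\Delta'}$. Then $j\notin\mathcal A$. Also $|j|<|a|$, because the other entries do not grow as the scale decreases.

Thus $(T_a^{\Delta'}/L)_a$ is a frame with label $(\mathcal A\setminus\{a\})\cup\{j\}$, whose weight exceeds $w(\mathcal A)$. Apply parts (C), (A) and (B) of Lemma 5.1 in turn. They give a frame at $(x,c\Delta)$ of weight $>w(\mathcal A)$ that lies in $G_\Delta-P$. Now (5.1) gives the second alternative.

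*Case 2: Case 1 fails, and some $R\in G-P$ has $|R|^{\mathcal A}_{x,\Delta}=0$ and $|R|_{x,\Delta}=1$.* Let $j$ index a largest entry of $R$. Then $R$ and the $T_a^\Delta/(2L^2)$ form a frame in $G_\Delta-P$ with label $\mathcal A\cup\{j\}$. Again (5.1) applies.

*Case 3: neither case holds.* Let $R=P^+-P^-$ with $P^\pm\in G$. Put
$$V^\pm=\sum_a([P^\pm-P]_{x,\delta_0})_a\,T_a,\qquad t=(1+L^2\#\mathcal A)^{-1}.$$
By convexity, $t(P^\pm-P-V^\pm)\in G-P$. These polynomials have zero $\mathcal A$-entries. Since Case 2 fails, their norms at $(x,\Delta)$ are less than $1$. Also $V^+-V^-=\sum_a([R]_{x,\Delta})_aT_a^\Delta$. Therefore
$$|R|_{x,\Delta}\le2/t+2L^2\#\mathcal A\,|R|^{\mathcal A}_{x,\Delta}.$$
This proves (5.3).

Next we show that, for a large constant $K$,
$$\text{(5.2) implies }\rho_x(G)\le K\Delta.\tag{5.4}$$
Suppose that $G$ carries a $\mathcal B$-basis at $(x,K\Delta)$ with $w(\mathcal B)>w(\mathcal A)$. Rescale it to a basis $(P_i)$ at $(x,\Delta)$. Then $KP_i\in G-G$, and the entries with $|j|>|i|$ are at most $1/K$ in absolute value.

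For some $s$ we have $\#\mathcal B_{\le s}>\#\mathcal A_{\le s}$. Choose $R=\sum_{i\in\mathcal B_{\le s}}t_iP_i$ with $\sum|t_i|=K$ and with zero entries on $\mathcal A_{\le s}$. Then $R\in G-G$, $|R|^{\mathcal A}_{x,\Delta}\le1$ and $|R|_{x,\Delta}\ge K/\#\mathcal I$. For large $K$ this contradicts (5.2).

To prove (A), put $\Delta'=2\Delta/c$, with $c$ from (5.3). If $\Delta'\le\delta_0$, then (5.3) gives (5.2) at $\Delta'$, and hence at $\Delta$ with a larger constant. If $\Delta'>\delta_0$, then (5.2) follows from the boundedness of $G$.

To prove (B), assume $\rho_x(G)>0$ and apply (5.3) at the scale $\min\{\Delta,\rho_x(G)/(2K)\}$. The first alternative is excluded by (5.4). ∎

## 6. Proof of the Main Lemma

We use downward induction on the weight. Fix a monotonic $\mathcal A$. Assume the Main Lemma, for every $M$, for all monotonic labels of larger weight. For $\mathcal A=\mathcal I$ this assumption is empty, so no separate base case is needed.

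### 6.1. Searching for a basis

**Lemma 6.1.** *For each $M\ge1$ there are constants $\Lambda_0,C_0,k_0$ and an efficient algorithm* Search *as follows. Its input is $x$, $0<\delta\le1$, $\Delta\ge\Lambda_0\delta$, a set $Y\subset E\cap B(x,\delta)$, and a closed ball $\Omega\subset\mathcal P$ for one of the norms $|\cdot|_{x,r}$. It does one of two things.*

- *It **accepts**, returning $P$ and a basis $(P_i)$ at $(x,\Delta/4)$ of weight $>w(\mathcal A)$. All $P\pm P_i$ lie in $\Omega$, and it returns fields showing $P\pm P_i\in\Gamma_\delta(Y,C_0)$.*
- *It **rejects**, returning $S\subset Y$ with $\#S\le k_0$ such that $\Omega\cap\Gamma_\delta(S,M)$ carries no basis at $(x,\Delta)$ of weight $>w(\mathcal A)$.*

*Proof.* Fix a label $\mathcal B$ with $w(\mathcal B)>w(\mathcal A)$. Call $S$ *consistent* if $\Omega\cap\Gamma_\delta(S,M)$ carries a $\mathcal B$-basis at $(x,\Delta)$. We shall either accept or find an inconsistent set of bounded size. If the latter happens for every $\mathcal B$, we reject with the union of these sets. We may assume that $\varnothing$ is consistent.

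Regard tuples $p=(s,P,(P_i)_{i\in\mathcal B})$ as points of a space $\mathbb R^d$. Let $\mathcal K(S)$ be the bounded convex set defined by
$$\tfrac12\le s\le1,\qquad(P_i/s)\text{ is a $\mathcal B$-basis at }(x,\Delta),\qquad P\pm P_i\in\Omega\cap\Gamma_\delta(S,2M).$$

*Step 1: testing a point.* Given $p$ and $Y'\subset Y$, we efficiently do one of two things. Either we find $T\subset Y'$ with $\#T\le k_1$ and $p\notin\mathcal K(T)$, or we *approve* $p$ and produce fields showing
$$P\pm P_i/2\in\Gamma_\delta(Y',C_0)\quad\text{for all }i.\tag{6.1}$$

If $p\notin\mathcal K(\varnothing)$, take $T=\varnothing$. Otherwise, by Lemma 5.1(A), the hull of $(P_i/2)$ contains a basis $(P_j')$ at $(x,\Delta/4)$. Set $\Lambda_0=4\Lambda(2M)$. Lemma 5.2, with parameter $2M$, supplies $M'$ and a monotonic $\mathcal A'$ with $w(\mathcal A')>w(\mathcal A)$.

For each $P'=P\pm P_i/2$, run the Main Lemma on $Y'$ with data $(\mathcal A',P',\delta,M')$. If every run returns a field, we have (6.1). Suppose that a run returns a set $T$ that is not free. If $p$ belonged to $\mathcal K(T)$, convexity would give $P'\pm P_j'\in\Gamma_\delta(T,2M)$ for all $j$, contradicting Lemma 5.2. So $p\notin\mathcal K(T)$.

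*Step 2: the size of a convex set.* Let $\mathcal K\subset\mathbb R^d$ be bounded, convex and nonempty, of dimension $j$. Let $v(\mathcal K)$ be the supremum of the $j$-volumes of simplices in $\mathcal K$, with $v=1$ if $j=0$. Choose a simplex $p_0,\dots,p_j$ in $\mathcal K$ of volume at least $v(\mathcal K)/2$. By Cramer's rule,
$$\mathcal K\subset\operatorname{Box}(\mathcal K):=\Big\{p_0+\sum_{l=1}^j\xi_l(p_l-p_0):|\xi_l|\le2\Big\}.$$

We use a form of the quantitative Helly theorem of [BKP]. Suppose that finitely many convex sets have bounded intersection $\mathcal K$. Then at most $2d(d+1)$ of them have an intersection that is empty if $\mathcal K$ is, and otherwise has dimension $\dim\mathcal K$ and $v\le Cv(\mathcal K)$.

The empty case is Helly's theorem. In the other case, the complement of $\operatorname{Box}(\mathcal K)$ is a union of $2d$ open half-spaces. Apply Helly's theorem to the family together with each half-space.

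*Step 3: improvement.* Let $k=\max\{2d(d+1)k_1,\,2(d+1)\#\mathcal I\}$. Let $\mathcal S$ be the family of consistent subsets of $Y$ of size at most $k$, with $S_0=\varnothing$. For $S\in\mathcal S$, put
$$\bar{\mathcal K}(S)=\bigcap_{T\subset S,\ \#T\le k_1}\mathcal K(T),\qquad\mu(S)=\big(-\dim\bar{\mathcal K}(S),\ -\log_2v(\bar{\mathcal K}(S))\big).$$
This makes sense because $\bar{\mathcal K}(S)\supset\mathcal K(S)\ne\varnothing$.

Write $j,v$ for the dimension and size of $\bar{\mathcal K}(S)$, and let $\sigma>0$ be a small constant. The procedure Improve$(Y',S)$ tests on $Y'$ all points of $\operatorname{Box}(\bar{\mathcal K}(S))$ with $\xi\in\sigma\mathbb Z^j$.

*Suppose that $j+1$ affinely independent points are approved.* Stop, and return their fields (6.1) as witnesses. Let $S'\in\mathcal S$ pass them with slack $L=L(k)$. By consistency, there is a tuple $q$ with $s=1$ that satisfies the conditions defining $\mathcal K(S')$ with $M$ in place of $2M$. Put $t=\min\{1/2,M/(LC_0)\}$. By (2.4), each of the $j+1$ points satisfies
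$$(1-t)q+t\,(s/2,P,(P_i/2))\in\mathcal K(S').$$
So $\bar{\mathcal K}(S')$ contains a $j$-simplex of volume at least $(t\sigma/2)^jv/2$. Hence $\mu(S')\le\mu(S)+C$.

*Suppose that no $j+1$ affinely independent points are approved.* Intersect $\bar{\mathcal K}(S)$ with the sets $\mathcal K(T)$ returned by the tests, and call the result $\mathcal K'$. It contains no $j+1$ affinely independent grid points.

If $j=0$, then $\mathcal K'$ is empty. If $j\ge1$, a simplex in $[-2,2]^j$ of volume at least $C\sigma$ contains a cube of side $2\sigma$, and hence $j+1$ affinely independent grid points. So $\mathcal K'$ is empty, or has dimension less than $j$, or has $v(\mathcal K')\le C\sigma v$.

Apply Step 2 to the sets $\mathcal K(T)$ that define $\mathcal K'$. Let $S'$ be the union of the selected sets $T$. Then $S'\subset Y'$ and $\#S'\le k$. If $S'$ is inconsistent, abort with $S'$. Otherwise $\mu(S')\ge\mu(S)+1$, provided $\sigma$ is small.

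Lemma 3.2 now produces either an inconsistent set or a point approved on $Y$. In the latter case we accept with $P$ and $(P_j')$. The required fields are convex combinations of those in (6.1). ∎

### 6.2. Calderón–Zygmund cubes

Fix the data $M,X,P_0,\delta_0$ of the Main Lemma. From now on, "free" refers to $(\mathcal A,P_0,\delta_0,M)$. *Whenever we check that a set of bounded size is free and it is not, we return that set and halt.* We begin by checking all singletons.

Call a field on $S$ *$t$-admissible* if it shows $P_0\in\Gamma_{\delta_0}(S,t)$. For $x\in S$, put
$$G(x,S)=\{H^x:H\text{ is $2M$-admissible on }S\},\qquad\rho(x,S)=\rho_x(G(x,S)).$$
Both decrease as $S$ grows. Directly from the definitions,
$$G(x,S)\subset\Gamma_\delta(S,2M)\ \text{ if }S\subset B(x,\delta),\qquad\rho(x,S)\le2M\delta_0.\tag{6.2}$$
For the second bound, note that a basis at $(x,\Delta)$ with $\Delta\ge\delta_0$ has $|P_i|_{x,\delta_0}\ge\Delta/\delta_0$.

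**(6.3)** Suppose that $x\in S\subset\tilde S$ and $\tilde S$ is free. Then some $M$-admissible field $H$ on $\tilde S$ has $\pi_{\mathcal A}[H^x-P_0]_{x,\delta_0}=0$, and Lemma 5.3 applies to $G(x,S)$ with $P=H^x$ and $L=3M+\#\mathcal I$.

To see this, let $H_a^\pm$ be fields on $\tilde S$ realizing $\xi=\pm e_a$ at $x$. Let $H$ be their average, and put $T_a=\frac12(H_a^+-H_a^-)^x$. If $\mathcal A=\varnothing$, any $M$-admissible field will do.

We always run Search with parameter $2M$, and we let $\Lambda_0,C_0,k_0$ be its constants. Put $k=\max\{k_0+1,2\#\mathcal I\}$ and $L=L(k)$. Then choose a constant $\Lambda\ge\max\{\Lambda_0,4M\}$ large enough for the next lemma.

For $\delta\le\delta_0$ and $x\in Y\subset X\cap B(x,\delta)$, let Probe$(x,Y,\delta)$ denote Search with $\Delta=\Lambda\delta$ and $\Omega=\{P:|P-P_0|_{x,\delta_0}\le2M\}$. On rejection, we add $x$ to the returned set.

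**Lemma 6.2.** *(A) If* Probe *rejects with $S$, then $\rho(x,S)\le\Lambda\delta$.*

*(B) Suppose that* Probe *accepts with $P,(P_i)$. Let $S\subset X\cap B(x,\delta)$ be free, and suppose that $P\pm P_i\in\Gamma_\delta(S,LC_0)$ for all $i$. Then $\rho(y,S)\ge c_1\delta$ for every $y\in S$.*

*Proof.* (A) By (6.2), $G(x,S)\subset\Omega\cap\Gamma_\delta(S,2M)$.

(B) Put $\Delta'=\Lambda\delta/4$, and let $(R_l)$ be the frame given by Lemma 5.1(B). Let $H_l^\pm$ show $P\pm R_l\in\Gamma_\delta(S,LC_0)$. These fields are $C$-admissible, since $P\pm R_l\in\Omega$. By (2.1) and (2.2),
$$[(H_l^+-H_l^-)^y]_{y,\Delta'}=2[R_l]_{x,\Delta'}+O(LC_0/\Lambda).$$
For large $\Lambda$, these differences form a frame at $(y,\Delta')$ of weight $>w(\mathcal A)$.

Since $S$ is free, it has an $M$-admissible field $H$. For a small constant $t$, the fields $(1-t)H+tH_l^\pm$ are $2M$-admissible. So $G(y,S)-G(y,S)$ contains $t$ times our frame. Apply (5.1). ∎

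A *mark* is a triple $(z,r,S)$ with $z\in S\subset X$, $\#S\le k$, $r>0$ and $\rho(z,S)\le\Lambda r$.

**Lemma 6.3.** *Unless we halt, we can efficiently compute at most $C\#X$ marks such that the $1$-Lipschitz function*
$$u(x):=\min_{(z,r,S)}\max\{|x-z|,r\}$$
*has the following properties for all $x\in X$. First, $u(x)\le\delta_0$. Second, if $X\cap B(x,u(x)/14)$ has at least two points, then each of its free subsets $S\ni x$ satisfies $\rho(x,S)\ge c_1u(x)/2$.*

*Proof.* All sidelengths below are powers of $2$. Let $\delta_1$ be the one in $(\delta_0/2,\delta_0]$. By (6.2), $(x,\delta_1,\{x\})$ is a mark for each $x\in X$. We record these marks, so that $u\le\delta_1$ on $X$.

Consider the $2^n$ translates of the dyadic grid by vectors in $\{0,1/3\}^n$. For $\delta\le1$, every ball of radius $\delta/7$ lies in a cube of side $\delta$ from one of these grids. Indeed, in each coordinate the endpoints of the two grids are at least $\delta/3$ apart.

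In each grid, we apply the following procedure to every cube $Q$ of side $\delta_1$ that contains at least two points of $X$.

*Step 1.* Descend from $Q$, always entering a child with the most points, until one point $x$ remains. Let $Q_\delta$ be the grid cube of side $\delta$ containing $x$, and put $N(\delta)=\#(X\cap Q_\delta)$. Then
$$N(2\delta)\le2^nN(\delta)\quad\text{for }2\delta\le\delta_Q.\tag{6.4}$$
Call $Q_\delta$ *settled* if $N(\delta)=1$ or Probe$(x,X\cap Q_\delta,\delta)$ has accepted. We shall find a settled cube $Q_{\delta_*}\subset Q$ and, unless $\delta_*=\delta_Q$, a mark $(x,2\delta_*,S)$.

*Step 2.* Let $\delta_-$ be the largest scale with $N(\delta_-)=1$. Let $\delta_+\le\delta_Q$ be the least scale with $N(\delta_+)\ge2N(\delta_-)$, or $\delta_Q$ if there is none. Probe $Q_{\delta_+}$. On acceptance, replace $\delta_-$ by $\delta_+$, recompute $\delta_+$, and repeat. If $Q$ itself is accepted, we are done with $\delta_*=\delta_Q$.

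Otherwise we reach a settled $Q_{\delta_-}$ and a rejected $Q_{\delta_+}$. By (6.4), $N(\delta_+)\le2^{n+1}N(\delta_-)$.

*Step 3.* We locate $\delta_*$ between these scales by Lemma 3.2. Let $\mathcal S$ consist of the free sets $S$ with $x\in S\subset X\cap Q_{\delta_+}$ and $\#S\le k$. Let $r(S)$ be the least scale $\delta\in(\delta_-,\delta_+)$ such that $S\subset Q_\delta$ and $\rho(x,S)\le\Lambda\delta$. If there is none, put $r(S)=\delta_+$. Let $\mu=-\log_2r$.

The procedure Improve$(Y,S)$ sets $\delta=r(S)/2$ and acts as follows.

- If $\delta=\delta_-$, it stops without witnesses. In this case $\mu(S)$ is maximal.
- Otherwise it calls Probe$(x,Y\cap Q_\delta,\delta)$. On rejection with $S'$, it checks that $S'$ is free and returns it. By Lemma 6.2(A), $r(S')\le\delta$.
- On acceptance, it stops and returns the fields as witnesses, with cube $Q_\delta$.

In the last case, suppose that $S'\in\mathcal S$ passes with slack $L$ and has $r(S')\le\delta$. Then $S'\subset Q_\delta$, and Lemma 6.2(B) gives $c_1\delta\le\rho(x,S')\le\Lambda r(S')$. Thus every passing $S'$ has $\mu(S')\le\mu(S)+C$.

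Lemma 3.2 yields a set $S$ for which $Q_{\delta_*}$ is settled, where $\delta_*=r(S)/2$. Record the mark $(x,2\delta_*,S)$. If $2\delta_*=\delta_+$, use instead the set returned by the rejection in Step 2.

*Step 4.* Apply the procedure recursively to the maximal grid cubes in $Q\setminus Q_{\delta_*}$ that contain at least two points.

We now count operations. The descents in Step 1 follow disjoint paths in the compressed quadtree, and the cubes of Step 4 are read off along these paths. The counts in Step 2 grow geometrically. So Steps 2 and 3 cost at most $CN(\delta_*)\log(2+\#X)$. The cubes $Q_{\delta_*}$ from different calls in one grid are disjoint. The whole computation is therefore efficient.

By construction, a grid cube of side at most $\delta_1$ with at least two points has one of two properties. Either it lies in an accepted cube, or it has side at least $r$ and contains $z$ for some recorded mark $(z,r,S)$.

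Let $x\in X$, and choose the scale $\delta\in[u(x)/2,u(x))$. The ball $B(x,u(x)/14)$ lies in a grid cube of side $\delta$. The second property would give $u(x)\le\delta$, so it fails for this cube. Hence, if the ball has at least two points, it lies in an accepted cube of side at least $u(x)/2$. Lemma 6.2(B) finishes the proof. ∎

For each $x\in X$, use approximate nearest neighbors in $\mathbb R^{n+1}$ to find a recorded mark $(z,r,S)$ with
$$\tilde u(x):=\max\{|x-z|,r\}\le2u(x).$$
Let $\eta\le1/56$ be a constant to be fixed in Section 6.4. Take the dyadic cube containing $x$ with side in $(\eta\tilde u(x)/2,\ \eta\tilde u(x)]$.

List the distinct cubes so obtained as $Q_\nu$, with sides $\delta_\nu$. For each, keep one point $x_\nu$ that produced it, together with its mark $(z_\nu,r_\nu,S_\nu')$. Put
$$u_\nu=\tilde u(x_\nu),\qquad S_\nu=S_\nu'\cup\{x_\nu\},\qquad Y_\nu=X\cap3Q_\nu.$$
The $Q_\nu$ cover $X$, and
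$$3Q_\nu\subset B(x_\nu,2\delta_\nu)\subset B(x_\nu,u(x_\nu)/14).\tag{6.5}$$
Since $u$ is $1$-Lipschitz, $\delta_\nu$ is comparable to $\eta u$ on $3Q_\nu$. So the $3Q_\nu$ have bounded overlap, and $\sum\#Y_\nu\le C\#X$. We compute the $Y_\nu$ by looking up, for each $x\in X$, boundedly many candidate cubes in a sorted list.

### 6.3. Transition jets

Check that each $S_\nu$ is free. Choose an $M$-admissible field $U_\nu$ on $S_\nu$ with $\pi_{\mathcal A}[U_\nu^{z_\nu}-P_0]_{z_\nu,\delta_0}=0$. Define $P_\nu:=U_\nu^{x_\nu}$.

**Lemma 6.4.** *The following hold with constants independent of $\eta$.*

*(A) If $H$ is $M$-admissible on $S_\nu$ and $\Delta\ge u_\nu$, then*
$$|H^{x_\nu}-P_\nu|_{x_\nu,\Delta}\le C_2\big(1+|H^{x_\nu}-P_0|^{\mathcal A}_{x_\nu,\Delta}\big).$$

*(B) If $S_\nu\cup S_{\nu'}$ is free and $\Delta=u_\nu+u_{\nu'}+|x_\nu-x_{\nu'}|$, then $|P_\nu-P_{\nu'}|_{x_\nu,\Delta}\le C$.*

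*Proof.* (A) Write $z=z_\nu$, so that $|z-x_\nu|\le\Delta$ and $\rho(z,S_\nu)\le\Lambda\Delta$. The polynomial $R=H^z-U_\nu^z$ lies in $G(z,S_\nu)-G(z,S_\nu)$. By (6.3) and Lemma 5.3(A) at scale $\Lambda\Delta$,
$$|R|_{z,\Delta}\le C\big(1+|H^z-P_0|^{\mathcal A}_{z,\Delta}\big)\le C\big(1+|H^{x_\nu}-P_0|^{\mathcal A}_{x_\nu,\Delta}\big).$$
The last step uses $\|H\|_0\le M$ and (2.3). Finally, $H^{x_\nu}-P_\nu$ differs from $R$ by at most $C$ in the norm at $(x_\nu,\Delta)$.

(B) Take an $M$-admissible field $H$ on $S_\nu\cup S_{\nu'}$ with $|H^{x_\nu}-P_0|^{\mathcal A}_{x_\nu,\Delta}=0$. By (2.3), $|H^{x_{\nu'}}-P_0|^{\mathcal A}_{x_{\nu'},\Delta}\le M$. Apply (A) to both $\nu$ and $\nu'$, and use $\|H\|_0\le M$. ∎

### 6.4. Local extension problem

**Lemma 6.5.** *Let $\eta$ be a small enough constant. For each $\nu$, unless we halt, we can compute a field $H_\nu$ showing $P_\nu\in\Gamma_{\delta_\nu}(Y_\nu,C)$. The computation is efficient in $\#Y_\nu$.*

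*Proof.* If $Y_\nu=\{x_\nu\}$, take $H_\nu^{x_\nu}=P_\nu$. Otherwise run Search on $Y_\nu$ with
$$x=x_\nu,\qquad\delta=2\delta_\nu,\qquad\Delta=c_2u_\nu,\qquad\Omega=\{P:|P-P_\nu|_{x_\nu,u_\nu}\le C_2+1\}.$$
The constant $c_2$ is chosen below, independently of $\eta$. We then take $\eta\le c_2/(2\Lambda_0)$, so that $\Delta\ge\Lambda_0\delta$. On acceptance, any one of the returned fields serves as $H_\nu$.

Suppose that Search rejects with $S$, and add $x_\nu$ to $S$. We claim that $S\cup S_\nu$ is not free, so that we may return it and halt.

Assume it is free. Apply (6.3) with $\tilde S=S\cup S_\nu$ and $G=G(x_\nu,S)$. By Lemma 6.4(A), the resulting center $P$ satisfies $|P-P_\nu|_{x_\nu,u_\nu}\le C_2$. Together with (6.2), this gives
$$G_{u_\nu/2}\subset\Omega\cap\Gamma_{2\delta_\nu}(S,2M).$$
By (6.5) and Lemma 6.3, $\rho_{x_\nu}(G)\ge c_1u_\nu/4$. Since $u_\nu/2\le\delta_0$, Lemma 5.3(B) gives $\rho_{x_\nu}(G_{u_\nu/2})>c_2u_\nu$ for a small constant $c_2$. This contradicts the rejection. ∎

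### 6.5. Partition of unity and conclusion

Choose piecewise polynomial $C^m$ cutoffs $0\le\varphi_\nu\le1$, equal to $1$ on $\frac32Q_\nu$ and supported in $2Q_\nu$, with $|\partial^\alpha\varphi_\nu|\le C\delta_\nu^{-|\alpha|}$. Put
$$\theta_\nu=\varphi_\nu\prod_{\nu'<\nu}(1-\varphi_{\nu'}),\qquad Z^x=\sum_{\nu:\,x\in2Q_\nu}J_x(\theta_\nu H_\nu^x)\quad(x\in X).$$
For $x,y\in X$, let $\mathcal N(x,y)$ be the set of $\nu$ for which $2Q_\nu$ contains $x$ or $y$. Let $S(x,y)$ be the union of the corresponding $S_\nu$. It has bounded size.

Check that $S(x,x)$ is free for every $x\in X$, and that $S(x,y)$ is free for every Callahan–Kosaraju pair. We claim that, if all checks succeed, $Z$ is $C$-admissible.

Consider a checked pair, possibly with $x=y$. First suppose that $|x-y|\le\delta_\nu/2$ for all $\nu\in\mathcal N(x,y)=\{\nu_1<\dots<\nu_l\}$. Then both points lie in every $Y_{\nu_i}$, and the $\delta_{\nu_i}$ are comparable. By Lemmas 6.4(B) and 6.5, the fields $H_{\nu_i}$ differ by at most $C$ at this scale on $\{x,y\}$.

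Put $Z_l=H_{\nu_l}$. For $i=l-1,\dots,1$, obtain $Z_i$ by gluing $H_{\nu_i}$ to $Z_{i+1}$ with the cutoff $\varphi_{\nu_i}$. Since $\prod_i(1-\varphi_{\nu_i})$ vanishes near $x$ and $y$, we have $Z_1=Z$ on $\{x,y\}$. Lemma 2.1, applied boundedly many times, gives
$$\|Z|_{\{x,y\}}\|\le C,\qquad|Z^x-P_\nu|_{x,\delta_\nu}\le C\ \text{ whenever }x\in2Q_\nu.\tag{6.6}$$
The case $x=y$ shows that every cost $\kappa_x(Z^x)$ is bounded and that the second estimate holds at every $x\in X$. Since $|P_\nu-P_0|_{x_\nu,\delta_0}\le M$, we also get $|Z^x-P_0|_{x,\delta_0}\le C$.

Now suppose that $|x-y|>\delta_\nu/2$ for some $\nu\in\mathcal N(x,y)$. Then $u(x),u(y)\le C|x-y|$. Choose $\nu,\nu'$ with $x\in Q_\nu$ and $y\in Q_{\nu'}$. The second estimate in (6.6) and Lemma 6.4(B) give $|Z^x-Z^y|_{x,|x-y|}\le C$.

By Lemma 2.2(A), $\|Z\|_0\le C$. This proves the claim, and we return $Z$. All steps are efficient, because $\sum\#Y_\nu\le C\#X$. The induction has at most $w(\mathcal I)+1$ stages, so all constants remain controlled. The Main Lemma is proved, and with it Theorems 2 and 3. ∎

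## 7. Bounded depth

### 7.1. Proof of Theorem 4

We work in a coordinate plane of $\mathbb R^n$, with coordinates $(s,t)$. Put $\ell=N-m+1$. We shall choose $h$ large in terms of $K$ and $N$, and then $\delta>0$ small. Let $E$ consist of the points
$$a_j=(j\delta,0)\quad(1\le j\le\ell),\qquad b_j=(j\delta,\delta)\quad(1\le j\le m-1).$$
For $T\subset\{1,\dots,\ell\}$, define
$$f_T(a_j)=\begin{cases}0,&j\in T,\\ \delta^m,&j\notin T,\end{cases}\qquad f_T(b_j)=\delta^2+h\delta^2(j\delta)^{m-2}+\delta^m.$$

**Claim 7.1.** *If $\#T\le m-2$ and $\delta$ is small, then $\|f_T\|_{C^m_+(E)}\le C_*$, where $C_*$ depends only on $m$ and $n$.*

*Proof.* Enlarge $T$ to a set $T'$ of size $m-2$. Put $p(s)=\prod_{j\in T'}(s-j\delta)$ and
$$\Phi=t^2\big(1+h(s^{m-2}-p(s))\big)+h\delta\,t\,p(s)+h^2\delta^2p(s)^2.$$
As $\delta\to0$, the coefficients of $\Phi$ tend to those of $t^2$. For small $\delta$, the factor multiplying $t^2$ is at least $1/2$ on $B(0,1)$, so $\Phi\ge\frac12(t+h\delta p)^2$ there. Thus $\chi\Phi\ge0$ and $\|\chi\Phi\|_{C^m}\le C$.

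The difference $f_T-\Phi$ vanishes at $a_j$ for $j\in T$. At every other point $a_j$ or $b_j$ it equals $\delta^m-h^2\delta^2p(j\delta)^2$. The subtracted term is $O(\delta^{2m-2})$. Since $m\ge3$, the difference lies in $[0,\delta^m]$ for small $\delta$. Hence
$$\chi\Phi+\sum_{z\in E}(f_T-\Phi)(z)\,\chi((\cdot-z)/\delta)$$
is a nonnegative interpolant. Its norm is bounded because the bumps have bounded overlap. ∎

Now let $T$ be arbitrary, and let $F\ge0$ interpolate $f_T$ with $\|F\|_{C^m}\le2KC_*$. Put $g(s)=\partial_tF(s,0)$. Since $F\ge0$,
$$g(j\delta)=0\quad\text{for }j\in T.\tag{7.1}$$

Take the $(m-2)$-th forward difference of $F(s,\delta)-F(s,0)$ at $s=\delta,\dots,(m-1)\delta$. The data show that it equals $(m-2)!\,h\delta^m+O(\delta^m)$. It also equals $\delta^{m-1}\partial_s^{m-2}\partial_tF$ at some point of $[0,\ell\delta]\times[0,\delta]$. This derivative is Lipschitz with constant $CK$. Therefore
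$$g^{(m-2)}=(m-2)!\,\delta\,(h+O(\ell K))\quad\text{on }[0,\ell\delta],\tag{7.2}$$
with an implied constant depending only on $m,n$. Choose $h=C\ell^2K$ with $C$ large.

*Proof of (A).* If $\#T=m-2$, then (7.1), (7.2) and the Lagrange remainder formula give
$$|g(0)|=\delta^{m-1}(h+O(\ell K))\prod_{j\in T}j.\tag{7.3}$$
Suppose that $S$ omits $a_i$ and $a_j$, where $i<j$. Choose a set $T_0$ of $m-3$ other indices. The functions $f_{T_0\cup\{i\}}/C_*$ and $f_{T_0\cup\{j\}}/C_*$ agree on $S$, and they have norm at most $1$ by Claim 7.1. Since $j/i\ge1+1/\ell$, (7.3) shows that their extensions have different gradients at $0$. This is a contradiction, so $\#S\ge\ell-1=N-m$.

*Proof of (B).* Let $\#T=m-1$. By Rolle's theorem, (7.1) and (7.2) are incompatible. Hence $\|f_T\|_{C^m_+(E)}\ge2KC_*$.

If $S_l$ omits some $a_j$ with $j\in T$, then $f_T=f_{T\setminus\{j\}}$ on $S_l$, and so $\|f_T\|_{C^m_+(S_l)}\le C_*$. Thus some $S_l$ contains all of $\{a_j:j\in T\}$. Counting the sets $T$ proves (B). ∎

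### 7.2. Proof of Corollary 5

Theorem 4(A) excludes all cases with $m\ge3$ and $n\ge2$. The remaining cases are known or elementary.

For $m=1$, use Lemma 2.3(B) with $F_x\equiv f(x)$ and $a=0$.

For $m=2$, [FJL, Theorem 1.1] gives bounded-depth operators that preserve the range $[-\tau,\tau]$, with sets of dependence independent of $\tau$. Apply it to $f-M$ with $\tau=M$ and norm bound $2M$, and add $M$.

Let $n=1$ and $m\ge2$. We may assume $N\ge m$. Let $r(x)$ be the smaller of $1$ and the distance from $x$ to its $m$-th nearest point of $E$. This function is positive and $1$-Lipschitz. Take a nonnegative Whitney partition of unity $(\theta_I)$ subordinate to intervals $I$ with centers $x_I$ and lengths $r(x_I)/10$.

Let $F_I$ be a nonnegative interpolant, of norm at most twice the infimum, on the $m$ points nearest $x_I$, chosen using only those values. These points include $E\cap I$. Let $F$ be a global interpolant of norm at most $2M$. Then
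$$|(F_I-F)^{(j)}|\le CMr(x_I)^{m-j}\quad\text{on }I,\qquad0\le j\le m.$$
This follows from Rolle's theorem if $r(x_I)<1$, and it is trivial otherwise. Hence $\sum\theta_IF_I$ is a nonnegative interpolant of norm at most $CM$, and it has bounded depth. ∎
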